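# FLUCTUATION EXPONENTS AND LARGE DEVIATIONS FOR POISSONIAN LAST PASSAGE PERCOLATION WITH REGULARLY VARYING WEIGHTS

Claude

*Autonomous unpublished manuscript*

We consider last passage percolation through a Poisson process in $\mathbb R^d$, $d\ge2$, whose points carry i.i.d. regularly varying weights of index $\alpha$. For $d<\alpha<(3d+1)/2$ we determine, up to constants, the order of the fluctuations of the passage time and of the geodesic. The exponents are $\chi=(d+1)/(2\alpha-d+1)$ and $\xi=(\alpha+1)/(2\alpha-d+1)$, as predicted by Zhang, Krug, and Biroli, Bouchaud and Potters. In the plane the result covers $2<\alpha<7/2$. We also find the precise probability of every upper deviation beyond the fluctuation scale, and show that a single weight causes it. The proofs apply the big jump decomposition of heavy-tailed large deviation theory at all scales simultaneously.

**1. Introduction and background.** Last passage percolation is a basic model of optimization in a random medium. Let $\Pi$ be a Poisson process on $\mathbb R^d\times(0,\infty)$, $d\ge2$, with intensity $dp\,F(dw)$, where $F$ is a probability distribution. A point $(p,w)$ of $\Pi$ has *location* $p$ and *weight* $w$. Write $p<q$ if this inequality holds in every coordinate. A *chain* from $p$ to $q$ is a set of points of $\Pi$ with locations $p<p_1<\dots<p_k<q$, $k\ge0$. The *passage time* $L(p,q)$ is the largest total weight of such a chain, and a maximizing chain is a *geodesic*. We put $\mathbf 1=(1,\dots,1)$ and $L_n=L(0,n\mathbf 1)$ for real $n>0$. This is Hammersley's model with random weights; see [10].

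Suppose that $\overline F(x)=F((x,\infty))$ is regularly varying with index $-\alpha$, where $\alpha>d$. Then $\mathrm EL_n/n$ converges to some $g\in(0,\infty)$. One expects $L_n-gn$ to be of order $n^\chi$ and the geodesic to lie at distance $n^\xi$ from the diagonal. For $d=2$ and constant weights, $\chi=1/3$ and $\xi=2/3$ [3, 16].

Heavy tails should change these values. Moving a distance $y$ away from the diagonal costs about $y^2/n$, so a weight $x$ justifies a detour of size $\sqrt{nx}$. The largest weight within reach therefore has size $b_n$, where

$$n^{(d+1)/2}\,b_n^{(d-1)/2}\,\overline F(b_n)\to1. \tag{1.1}$$

If this weight sets the scale of the fluctuations, then

$$\chi=\frac{d+1}{2\alpha-d+1},\qquad \xi=\frac{1+\chi}2=\frac{\alpha+1}{2\alpha-d+1}. \tag{1.2}$$

This prediction goes back to Zhang [21] and Krug [18]. For directed polymers in the plane it is conjectured to hold for $2<\alpha<5$; see Biroli, Bouchaud and Potters [8] and the simulations in [13].

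The rigorous work concerns mainly other regimes. Hambly and Martin [14] found the scaling limit for $\alpha<2$ in the plane, where the largest weights account for the whole passage time. Auffinger and Louidor [2], Dey and Zygouras [11] and Berger and Torri [5] treated polymers with $\alpha<2$ or with a coupling constant tending to zero. Ganguly, Ginsburg and Nam [12] studied the borderline index $\alpha=2$ in the plane. As we recall it, their paper also has a lower bound on the fluctuations of a Poissonian model with $\alpha>2$, and we claim no priority for lower bounds on $\chi$. We know of no upper bound of the predicted order for any $\alpha>d$. The difficulty is that the weights below $b_n$ cannot be discarded. They contribute an amount of order $n$, and this has to be controlled with an error of order $b_n$.

Our approach comes from the large deviation theory of regularly varying random walks, which originates with A. V. Nagaev and was given a functional form by Hult, Lindskog, Mikosch and Samorodnitsky [15]. Their proof distinguishes whether a walk has no, one or several large steps, and controls the small steps by an exponential inequality. We cut a geodesic at its large weights in the same way. The pieces in between are independent, but they are themselves passage times, and the exponential inequality for them is not available in advance. In Theorem 2.1 we obtain it by induction on the truncation level, using the same cutting at every lower level.

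Throughout the paper we assume that

$$d<\alpha<(3d+1)/2, \tag{1.3}$$

which is equivalent to $1/2<\chi<1$. In Theorem 3.1 we show that

$$\mathrm P(L_n-gn>x)\sim c_*\,n^{(d+1)/2}x^{(d-1)/2}\,\overline F(x),\qquad b_n\ll x\ll n,$$

with an explicit constant $c_*$. From this and Theorem 2.1 we derive our main result, Theorem 4.1: both $|L_n-gn|$ and the largest weight on the geodesic are of exact order $b_n$, and the distance of the geodesic from the diagonal is of exact order $\sqrt{nb_n}$. This proves (1.2) under (1.3) in every dimension.

The planar range $7/2\le\alpha<5$ and the lattice model are not covered. Nor do we prove that $(L_n-gn)/b_n$ has only one limit law.

We now fix notation. The letters $c,C$ denote positive constants depending only on $d$ and $F$. If there are several geodesics, one is chosen by an arbitrary measurable rule. We use the Mecke formula [19], and Potter's bounds and the uniform convergence theorem [7], in their standard forms.

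For $z\in\mathbb R^d$ let $\tau(z)=d^{-1}\sum_iz_i$ and $z^\perp=z-\tau(z)\mathbf 1$. For $z>0$ let

$$\rho(z)=(z_1\cdots z_d)^{1/d},\qquad \kappa(z)=\tau(z)-\rho(z)\ge0 .$$

The function $\kappa$ is convex and homogeneous, hence subadditive. Taylor's formula and compactness of the simplex give

$$c\frac{|z^\perp|^2}{\tau(z)}\le\kappa(z)\le C\frac{|z^\perp|^2}{\tau(z)},\qquad \kappa(z)\sim\frac{|z^\perp|^2}{2d\,\tau(z)}\quad\text{as }\frac{|z^\perp|}{\tau(z)}\to0. \tag{1.4}$$

Since $dz=\sqrt d\,d\tau\,dz^\perp$, it follows that, for $a,T>0$,

$$\int_{z>0}e^{-\kappa(z)/a-\tau(z)/T}\,dz\le Ca^{(d-1)/2}T^{(d+1)/2}. \tag{1.5}$$

After multiplying the weights by a constant, we may assume that $F((0,1])>0$.

DEFINITION 1.1. The elements of $\mathcal U=\{1,2,4,\dots\}$ are called *levels*. For $u\in\mathcal U$, the *truncated passage time* $L^u(p,q)$ is defined like $L(p,q)$, using only points of weight at most $u$. We write $L^u_r=L^u(0,r\mathbf 1)$, $m_u(r)=\mathrm EL^u_r$ and $m(r)=\mathrm EL_r$. The *time scale* of level $u$ is

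$$t(u)=\big(u^{(d-1)/2}\,\overline F(u)\big)^{-2/(d+1)}.$$

REMARK 1.1. (i) The function $t$ is regularly varying with index $\theta=1/\chi\in(1,2)$, and (1.1) says that $t(b_n)\sim n$. For $w\in\mathcal U$, with sums taken over levels,

$$\sum_{u\le w}\frac{u^2}{t(u)}\le C\frac{w^2}{t(w)},\qquad \sum_{u\ge w}\frac u{t(u)}\le C\frac w{t(w)}. \tag{1.6}$$

In particular, $t(w)\le Cw^2$.

(ii) Positive diagonal maps of determinant one preserve the order and the law of $\Pi$. Hence $L^u(p,q)$ has the law of $L^u_{\rho(q-p)}$.

(iii) Let $\ell_r(s)$ be the largest cardinality of a chain from $0$ to $r\mathbf 1$ with all weights above $s$. The mean number of such chains with $k$ points is $(\overline F(s)r^d)^k/(k!)^d$. Therefore,

$$\mathrm E\ell_r(s)\le\log\mathrm Ee^{\ell_r(s)}\le Cr\,\overline F(s)^{1/d}. \tag{1.7}$$

As $L_r\le\int_0^\infty\ell_r(s)\,ds$ and $\alpha>d$, we have $m(r)\le Cr$.

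(iv) The functions $m$ and $m_u$ are nondecreasing and superadditive. Thus $g=\sup_rm(r)/r$, and $g_u=\lim_r m_u(r)/r=\sup_rm_u(r)/r$ increases to $g$. With $c_0=m_1(1)>0$, we have $g_u\ge c_0$ and $m_u(r)\ge c_0(r-1)$. The function

$$h_u(r)=g_ur-m_u(r)$$

is subadditive, with values in $[0,gr]$. We put $\overline h_u(r)=\sup_{s\le r}h_u(s)$.

The one further result we need is Wu's modified logarithmic Sobolev inequality [20]. Write $\operatorname{Ent}(Y)=\mathrm E(Y\log Y)-\mathrm EY\log\mathrm EY$.

THEOREM 1.1 (Wu). *Let $\Pi$ be a Poisson process with finite intensity measure $\nu$, and let $G=G(\Pi)$ satisfy $|G|\le a(1+\#\Pi)$ for some $a$. With $D_xG=G(\Pi+\delta_x)-G(\Pi)$,*

$$\operatorname{Ent}(e^G)\le\mathrm E\int e^G\big(D_xG\,e^{D_xG}-e^{D_xG}+1\big)\,\nu(dx).$$

By the Mecke formula, the right-hand side equals

$$\mathrm E\Big[e^G\sum_{x\in\Pi}\phi\big(G(\Pi)-G(\Pi-\delta_x)\big)\Big],\qquad \phi(s)=e^{-s}-1+s. \tag{1.8}$$

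**2. Exponential bounds for truncated passage times.** This section supplies the estimate that plays the role of the Fuk–Nagaev inequality in [15]. Over a distance $t(u)$, the passage time truncated at $u$ differs from its linear approximation by an amount of order $u$.

THEOREM 2.1. *Assume* (1.3). *There are constants $A,K$ such that, for all $u\in\mathcal U$, $r>0$ and both signs,*

$$\log\mathrm E\exp\{\pm(L^u_r-g_ur)/u\}\le A+Kr/t(u). \tag{2.1}$$

*Moreover, for levels $u\ge2$,*

$$g-g_u\le\frac{Cu}{t(u)},\qquad \operatorname{var}(L_r^u)+h_u(r)^2\le Cu^2\Big(1+\frac r{t(u)}\Big). \tag{2.2}$$

REMARK 2.1. For large $n$, every level $u\ge b_n$ has $t(u)\ge cn$. By Remark 1.1(ii), the theorem then gives

$$\mathrm E\exp\{\pm(L^u(0,z)-g\rho(z))/u\}\le C,\qquad u\ge b_n,\ \ \rho(z)\le2n. \tag{2.3}$$

REMARK 2.2. The proof combines several known devices. Lemma 2.1 is the entropy argument of Bobkov and Götze [9]. A first moment count of chains of small cost, related to Lemma 2.2, is used by Berger and Torri [6]. Lemma 2.4 follows the approach of Alexander [1] and Kesten [17] to the mean, together with the device of stepping back from a cell used in [4]. The main new point is Lemma 2.3, whose small factor $1/\mu$ lets the induction close with fixed constants.

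We prepare the proof with four lemmas. Let $Q^w_r$ be the sum of the squared weights on the geodesic for $L^w_r$, and put

$$\Lambda_w(r)=\log\mathrm E\exp\{2Q^w_r/w^2\}.$$

This is finite by comparison with the number of points in the cube.

LEMMA 2.1. *For $w\in\mathcal U$ and $|\lambda|\le1/w$,*

$$\log\mathrm E\exp\{\lambda(L^w_r-m_w(r))\}\le\lambda^2w^2\Lambda_w(r).$$

PROOF. Write $Q=Q^w_r$ and $G=\lambda L^w_r$. Deleting a point of the geodesic lowers $L^w_r$ by at most its weight, and deleting any other point has no effect. Since $\phi(s)\le s^2$ for $|s|\le1$, Theorem 1.1 and (1.8) give $\operatorname{Ent}(e^G)\le\lambda^2\mathrm E(Qe^G)$.

Now apply the duality inequality $\mathrm E(Ye^G)\le\operatorname{Ent}(e^G)+\mathrm Ee^G\log\mathrm Ee^Y$ with $Y=2\lambda^2Q$. Together with Jensen's inequality, it yields

$$\operatorname{Ent}(e^G)/\mathrm Ee^G\le\log\mathrm Ee^{2\lambda^2Q}\le\lambda^2w^2\Lambda_w(r).$$

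If $\psi(\lambda)$ is the logarithmic moment generating function in the statement, the left-hand side equals $\lambda^2(\psi(\lambda)/\lambda)'$. Since $\psi(\lambda)/\lambda\to0$ as $\lambda\to0$, integration proves the lemma. □

Given $A,K\ge1$, call a level $u$ *good* if (2.1) holds for all $r>0$ and both signs. For $\mu\ge32$ define

$$Z_u(r)=\sum_{k\ge0}e^{\mu k}\sum_{p_1<\dots<p_k}\ \prod_{i=0}^k\exp\Big\{\frac{L^u(p_i,p_{i+1})-g_u\tau(p_{i+1}-p_i)}u\Big\}.$$

The inner sum is over chains from $p_0=0$ to $p_{k+1}=r\mathbf 1$ whose weights all exceed $u$. Note that $\sum_i\tau(p_{i+1}-p_i)=r$.

LEMMA 2.2. *There is $K_0=K_0(A,\mu)$ such that, if $K\ge K_0$ and $u$ is good, then*

$$\mathrm EZ_u(r)\le2e^{A+2Kr/t(u)},\qquad g_{2u}-g_u\le2Ku/t(u).$$

PROOF. For $z>0$ put

$$f(z)=e^{-2K\tau(z)/t(u)}\,\mathrm E\exp\{(L^u(0,z)-g_u\tau(z))/u\}.$$

Since $u$ is good and $\rho\le\tau$,

$$f(z)\le\exp\{A-c_0\kappa(z)/u-K\tau(z)/t(u)\}.$$

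Hence $f\le e^A$. By (1.5) and the definition of $t(u)$,

$$e^\mu\,\overline F(u)\int_{z>0}f(z)\,dz\le Ce^{\mu+A}K^{-(d+1)/2}\le\tfrac12$$

once $K\ge K_0$.

The points of weight above $u$ form a Poisson process of intensity $\overline F(u)$, independent of $L^u$. For fixed $p_1<\dots<p_k$, the variables $L^u(p_i,p_{i+1})$ depend on disjoint boxes and are independent. We apply the Mecke formula, bound the last factor $f$ by $e^A$, and integrate the others. This gives

$$e^{-2Kr/t(u)}\,\mathrm EZ_u(r)\le e^A\sum_{k\ge0}2^{-k}=2e^A.$$

For the second claim, cut the geodesic for $L^{2u}_r$ at its weights above $u$. Each of them is at most $2u\le\mu u$, so $\exp\{(L^{2u}_r-g_ur)/u\}\le Z_u(r)$. Take expectations, use Jensen's inequality and let $r\to\infty$. □

LEMMA 2.3. *Let $w\ge2$ be a level and $K\ge K_0(A,\mu)$. If all levels $u<w$ are good, then*

$$\Lambda_w(r)\le\frac C\mu\Big(A+\frac{Kr}{t(w)}\Big)+\frac{Cr}{t(w)},$$

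*where $C$ does not depend on $A$, $K$ or $\mu$.*

PROOF. Let $N_u$ be the number of weights above $u$ on the geodesic for $L^w_r$, and let $S_u$ be their sum. Then $N_u=0$ for $u\ge w$, and

$$S_u\le u\sum_{j\ge0}2^{j+1}N_{2^ju}.$$

Fix a level $u<w$ and let $p_1<\dots<p_{N_u}$ be the locations of these weights. We have

$$L^u_r\le L^w_r\le S_u+\sum_iL^u(p_i,p_{i+1}).$$

Keeping only the term of this chain in $Z_u(r)$, we find that

$$\mu N_u\le R_u+\sum_{j\ge0}2^{j+1}N_{2^ju},\qquad R_u=\log Z_u(r)-\frac{L^u_r-g_ur}u.$$

Multiply by $u^2$ and sum over $u<w$. With $\Sigma=\sum_uu^2N_u$, the result is

$$\mu\Sigma\le\sum_{u<w}u^2R_u+\sum_{j\ge0}2^{1-j}\,\Sigma=\sum_{u<w}u^2R_u+4\Sigma .$$

Thus $\Sigma\le(2/\mu)\sum_{u<w}u^2R_u$. The weights not exceeding $1$ contribute at most $L^1_r$ to $Q^w_r$, so $Q^w_r\le L^1_r+4\Sigma$. Consequently,

$$\frac{2Q^w_r}{w^2}\le\frac2{w^2}\,L^1_r+\sum_{u<w}\frac{32u^2}{\mu w^2}\cdot\frac{R_u}2. \tag{2.4}$$

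The coefficients of $L_r^1$ and of the variables $R_u/2$ add up to at most $1/2+1/3$. By (1.7), $\log\mathrm Ee^{L^1_r}\le Cr$. By the Cauchy–Schwarz inequality, Lemma 2.2 and (2.1) with the minus sign,

$$\log\mathrm Ee^{R_u/2}\le2(A+Kr/t(u)).$$

Hölder's inequality applied to (2.4) now gives

$$\Lambda_w(r)\le\frac{Cr}{w^2}+\frac{64}\mu\sum_{u<w}\frac{u^2}{w^2}\Big(A+\frac{Kr}{t(u)}\Big),$$

and (1.6) completes the proof. □

The last lemma converts concentration into a bound on the mean without a logarithmic loss.

LEMMA 2.4. *For each $\varepsilon\in(0,1/4]$ there is $C_\varepsilon$ with the following property. Let $w\in\mathcal U$, $a\ge1$, $B\ge0$ and $T>0$, and suppose that*

$$\log\mathrm E\exp\{(L^w_r-m_w(r))/a\}\le B\qquad\text{for all }r\le T.$$

*Then $\overline h_w(T)\le2\overline h_w(\varepsilon T)+a(B+C_\varepsilon)$.*

PROOF. The hypothesis persists when $T$ is decreased, so it suffices to bound $h_w(T)$. If $\varepsilon T\le4a$, then $h_w(T)\le gT\le4ga/\varepsilon$. Assume that $\varepsilon T>4a$, and put $S=(1-2\varepsilon)T$.

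Tile the hyperplane $\{\tau=0\}$ by translates $H_y$ of a cube of diameter $\sqrt{\varepsilon Ta}\le\varepsilon T/2$, with centers $y$ in a lattice $\Gamma$. Define

$$Y_y=\sup\{L^w(p,q):\ p\in H_0,\ q\in S\mathbf 1+H_y,\ p<q\},\qquad\sup\varnothing=-\infty .$$

Join the points of a chain from $0$ to $kS\mathbf 1$ by line segments, and record the cubes in which this line crosses the hyperplanes $\{\tau=iS\}$. Almost surely no point of $\Pi$ lies on these hyperplanes, and the slabs between them are independent. Summing over the possible cubes gives

$$\mathrm Ee^{L^w_{kS}/a}\le\Big(\sum_{y\in\Gamma}\mathrm Ee^{Y_y/a}\Big)^k.$$

By Jensen's inequality, letting $k\to\infty$,

$$g_wS\le a\log\sum_{y\in\Gamma}\mathrm Ee^{Y_y/a}. \tag{2.5}$$

Fix $y$ for which admissible pairs $p<q$ exist. The supremum $Y_y$ is over finitely many values. It is therefore attained at a pair $(p^*,q^*)$, which we choose as a function of the points in the slab $\{0<\tau<S\}$. Let $p^-=-\varepsilon T\mathbf 1$ and $q^+=(S+\varepsilon T)\mathbf 1+y$. Then $p^-<p^*<q^*<q^+$ and

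$$L^w(p^-,q^+)\ge L^w(p^-,p^*)+Y_y+L^w(q^*,q^+).$$

By (1.4), both $\rho(p^*-p^-)$ and $\rho(q^+-q^*)$ lie in $[\varepsilon T-Ca,\varepsilon T]$. The two outer passage times use only points outside the slab. Given the slab, each therefore has mean at least $g_w\varepsilon T-Ca-\overline h_w(\varepsilon T)$. The conditional Jensen inequality yields

$$\mathrm Ee^{Y_y/a}\le C\exp\{2(\overline h_w(\varepsilon T)-g_w\varepsilon T)/a\}\;\mathrm Ee^{L^w(p^-,q^+)/a}. \tag{2.6}$$

Next, $\rho(q^+-p^-)=T-\kappa_y$, where $\kappa_y=\kappa(T\mathbf 1+y)\ge c|y|^2/T$. Superadditivity gives $m_w(T-\kappa_y)\le m_w(T)-c_0(\kappa_y-1)$. By the hypothesis,

$$\mathrm Ee^{L^w(p^-,q^+)/a}\le C\exp\{B+m_w(T)/a-c|y|^2/(Ta)\}. \tag{2.7}$$

The sum of $e^{-c|y|^2/(Ta)}$ over $\Gamma$ is bounded by a constant depending only on $\varepsilon$, $d$ and $F$. Inserting (2.6) and (2.7) into (2.5), and using $S+2\varepsilon T=T$, we obtain the assertion. □

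PROOF OF THEOREM 2.1. We show by induction that all levels are good. The constants are chosen in the order $\varepsilon,A,\mu,K$, independently of the level, and $K\ge K_0(A,\mu)$.

Since $0\le L^u_r/u\le\ell_r(0)$, it follows from (1.7) that the levels $u\le32$ are good if $K$ is large. Let $w\ge64$ and suppose that all smaller levels are good. If $\mu$ and $K$ are large enough, Lemma 2.3 gives

$$\Lambda_w(r)\le\tfrac1{64}(A+Kr/t(w)). \tag{2.8}$$

Put $u=w/32$. By (2.1) and Jensen's inequality, $h_u(r)\le u(A+Kr/t(u))$. Five applications of Lemma 2.2 and the regular variation of $t$ give $g_w-g_u\le CKw/t(w)$. Hence

$$h_w(r)\le h_u(r)+(g_w-g_u)r\le\frac{Aw}{32}+\frac{C_1Kwr}{t(w)},$$

where $C_1\ge1$ depends only on $d$ and $F$. With $\varepsilon=1/(32C_1)$ and $T=At(w)/K$, this shows that $\overline h_w(\varepsilon T)\le Aw/16$.

By Lemma 2.1 and (2.8), Lemma 2.4 applies with $a=w$ and $B=A/32$. Provided that $A\ge11C_\varepsilon$, it gives

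$$\overline h_w(T)\le Aw/8+w(A/32+C_\varepsilon)\le Aw/4 .$$

Subadditivity extends this to

$$h_w(r)\le(1+r/T)\,\frac{Aw}4=\frac w4\Big(A+\frac{Kr}{t(w)}\Big),\qquad r>0.$$

By Lemma 2.1, the left-hand side of (2.1) at level $w$ is at most $\Lambda_w(r)+h_w(r)/w$. Thus $w$ is good, and (2.1) is proved.

The first bound in (2.2) follows from Lemma 2.2, (1.6) and $g_u\uparrow g$. Put $a(r)=u(1+r/t(u))^{1/2}$. Lemmas 2.1 and 2.3 give

$$\log\mathrm Ee^{\lambda(L^u_r-m_u(r))}\le C\lambda^2a(r)^2,\qquad|\lambda|\le1/u,$$

and the variance bound follows by letting $\lambda\to0$.

Finally, Lemma 2.4 with $a=a(T)$ and $\varepsilon=1/64$ shows that $\overline h_u(T)\le2\overline h_u(T/64)+Ca(T)$. By (2.1), $\overline h_u(t(u))\le Cu$. For $T>t(u)$, iterate up to the first $k$ with $64^{-k}T\le t(u)$. This gives

$$\overline h_u(T)\le Cu\sqrt{T/t(u)}\sum_{j<k}2^j8^{-j}+C2^ku\le Ca(T).\qquad\square$$

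**3. Large deviations of the passage time.** We now return to the untruncated model. For $p\in(0,n)^d$ put

$$\kappa_n(p)=\kappa(p)+\kappa(n\mathbf 1-p)=n-\rho(p)-\rho(n\mathbf 1-p).$$

To first order, passing through $p$ costs $g\kappa_n(p)$. A point $(p,w)$ should therefore produce an excess above $x$ when $w>x+g\kappa_n(p)$. The mean number of such points is

$$I_n(x)=\int_{(0,n)^d}\overline F(x+g\kappa_n(p))\,dp .$$

Let $M_n$ be the largest weight on the geodesic for $L_n$, and let $\mathbf p_n$ be its location. We set $M_n=0$ if the geodesic is empty.

THEOREM 3.1. *Assume* (1.3), *and let $n\to\infty$ and $x/b_n\to\infty$. Then*

$$\mathrm P(L_n-gn>x)\sim I_n(x). \tag{3.1}$$

*Given $L_n-gn>x$, the second largest weight on the geodesic is $o(x)$ in probability. The conditional law of $(\mathbf p_n,M_n)$ is within $o(1)$, in total variation, of the normalized restriction of $dp\,F(dw)$ to $\{p\in(0,n)^d,\ w>x+g\kappa_n(p)\}$.*

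*If, in addition, $x/n\to0$, then*

$$I_n(x)\sim c_*\,n^{(d+1)/2}x^{(d-1)/2}\,\overline F(x), \tag{3.2}$$

*where, with $\beta=\alpha-(d-1)/2$,*

$$c_*=\sqrt d\,\Big(\frac{2\pi d}g\Big)^{(d-1)/2}\frac{\Gamma((d+1)/2)^2}{d!}\,\frac{\Gamma(\beta)}{\Gamma(\alpha)} .$$

REMARK 3.1. Relation (3.1) is the analogue of Nagaev's relation (1.2) in [15]. By (1.1) and a diagonal argument, the theorem implies that

$$\lim_{y\to\infty}\limsup_{n\to\infty}\big|y^\beta\,\mathrm P(L_n-gn>yb_n)-c_*\big|=0. \tag{3.3}$$

The proof needs some volume estimates. Put $V_n(x)=n^{(d+1)/2}(x\wedge n)^{(d-1)/2}$.

LEMMA 3.1. *For large $n$, $x\ge b_n$ and $y=x/b_n$,*

$$\int_{(0,n)^d}e^{-g\kappa_n(p)/(2x)}\,dp\le CV_n(x),\qquad c\le\frac{I_n(x)}{V_n(x)\overline F(x)}\le C, \tag{3.4}$$

$$cy^{-\alpha-1}\le V_n(x)\overline F(x)\le C/y. \tag{3.5}$$

PROOF. By (1.4), $\kappa_n(p)\ge c|p^\perp|^2/n$. This gives the first bound. Potter's bounds give

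$$\overline F(x+g\kappa_n(p))\le C\overline F(x)\big(1+|p^\perp|^2/(nx)\big)^{-\alpha+1/2},$$

and the upper bound on $I_n(x)$ follows by integration. For the lower bound, integrate only over $n/3\le\tau(p)\le2n/3$ and $|p^\perp|\le\frac14\sqrt{n(x\wedge n)}$, where $\kappa_n(p)\le Cx$.

Finally, $V_n(b_n)\overline F(b_n)\to1$ and $1\le V_n(x)/V_n(b_n)\le y^{(d-1)/2}$, while

$$cy^{-\alpha-1}\le\overline F(x)/\overline F(b_n)\le Cy^{-\alpha+1/2}.$$

Since $\alpha-d/2>1$, (3.5) follows. □

PROOF OF THEOREM 3.1. Write $G=\{L_n-gn>x\}$, $y=x/b_n$ and $q=V_n(x)\overline F(x)$. Let $\eta=1/(4\alpha+4)$, and choose the level $v$ with $v\le xy^{-\eta}<2v$. Eventually $v\ge b_n$. Call a weight *large* if it exceeds $v$. By Potter's bounds and (3.5), the quantity $q'=V_n(x)\overline F(v)$ satisfies

$$q'\le Cqy^{1/4},\qquad (q')^2=o(q). \tag{3.6}$$

As in the proof of Lemma 2.1 in [15], we split $G$ according to the number of large weights.

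(i) *No large weight on the geodesic.* By (2.3) and (3.5), this part of $G$ has probability at most

$$\mathrm P(L^v_n>gn+x)\le Ce^{-x/v}\le Ce^{-y^\eta}=o(q).$$

(ii) *At least two large weights.* Let $U_0$ be the smallest level with $U_0\ge x$, and let $U$ be the smallest level with $U\ge\max(x,M_n)$. The geodesic contains two points with large weights, at locations $p<p'$. If $U>U_0$, we can choose them so that one weight exceeds $U/2$. On $G$,

$$L^U(0,p)+L^U(p,p')+L^U(p',n\mathbf 1)\ge gn-2U. \tag{3.7}$$

For deterministic $U,p,p'$, the three terms are independent. By (2.3) and Markov's inequality, (3.7) has probability at most

$$C\exp\Big\{-\frac gU\big(\kappa(p)+\kappa(p'-p)+\kappa(n\mathbf 1-p')\big)\Big\}\le C\exp\Big\{-\frac g{2U}\big(\kappa_n(p)+\kappa_n(p')\big)\Big\},$$

where we used the subadditivity of $\kappa$. By the Mecke formula and (3.4), this part of $G$ has probability at most

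$$C\overline F(v)^2V_n(U_0)^2+C\overline F(v)\sum_{U>U_0}\overline F(U/2)V_n(U)^2\le C(q')^2=o(q).$$

The sum was bounded using $V_n(U)^2\le V_n(x)^2(U/x)^{d-1}$ and $\alpha>d-1$.

(iii) *Exactly one large weight.* For $p\in(0,n)^d$ define

$$E_p=L^v(0,p)+L^v(p,n\mathbf 1)-gn+g\kappa_n(p).$$

Every point $(p,w)$ of $\Pi$ in the cube satisfies

$$L_n-gn\ge w-g\kappa_n(p)+E_p, \tag{3.8}$$

with equality if it is the only point of large weight on the geodesic. By (2.3), $\mathrm P(|E_p|>s)\le Ce^{-s/v}$. Fix $\varepsilon\in(0,1/2)$. The probability that some point of large weight has $|E_p|>\varepsilon(x+g\kappa_n(p))$ is at most

$$C\overline F(v)\int_{(0,n)^d}e^{-\varepsilon(x+g\kappa_n(p))/v}\,dp\le Cq'e^{-\varepsilon y^\eta}=o(q).$$

Let $\mathcal R(s)=\{(p,w):p\in(0,n)^d,\ w>s(x+g\kappa_n(p))\}$. Outside an event of probability $o(q)$, (i), (ii) and (3.8) give two implications. If $\Pi$ has a point in $\mathcal R(1+\varepsilon)$, then $G$ occurs. If $G$ occurs, then $M_n$ is the only large weight on the geodesic and $(\mathbf p_n,M_n)\in\mathcal R(1-\varepsilon)$.

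By regular variation, the number of points in $\mathcal R(s)$ is Poisson with mean $(1+o(1))s^{-\alpha}I_n(x)$, which tends to zero. Thus $\mathcal R(1-\varepsilon)$ contains two or more points with probability $O(q^2)$. Also, $\mathcal R(1-\varepsilon)\setminus\mathcal R(1+\varepsilon)$ contains a point with probability at most $(C\varepsilon+o(1))q$. Since $\varepsilon$ is arbitrary, up to probability $o(q)$ the event $G$ coincides with the event that $\mathcal R(1)$ contains exactly one point, and that point is $(\mathbf p_n,M_n)$. In view of (3.4) and $v=o(x)$, this proves (3.1) and the conditional statements.

Suppose now that $x/n\to0$, and substitute $p=ns\mathbf 1+\sqrt{nx}\,z$ with $\tau(z)=0$. By (1.4), $\kappa_n(p)/x\to|z|^2/(2ds(1-s))$. The bound in the proof of Lemma 3.1 permits dominated convergence, so

$$\frac{I_n(x)}{V_n(x)\overline F(x)}\to\sqrt d\int_0^1\!\!\int_{\mathbb R^{d-1}}\Big(1+\frac{g|z|^2}{2ds(1-s)}\Big)^{-\alpha}dz\,ds=c_*.\qquad\square$$

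**4. Fluctuation exponents.** In this section we establish (1.2). Let $\Delta_n$ be the maximum of $|p^\perp|$ over the locations $p$ of the geodesic for $L_n$, with $\Delta_n=0$ for an empty geodesic.

THEOREM 4.1. *Assume* (1.3). *If $Y_n$ is any one of*

$$\frac{|L_n-gn|}{b_n},\qquad\frac{M_n}{b_n},\qquad\frac{\Delta_n}{\sqrt{nb_n}},$$

*then*

$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\mathrm P\big(Y_n\notin[\delta,1/\delta]\big)=0. \tag{4.1}$$

*Moreover, no other centering reduces the order of the fluctuations:*

$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\,\sup_{a\in\mathbb R}\mathrm P(|L_n-a|\le\delta b_n)=0. \tag{4.2}$$

REMARK 4.1. Since $b_n$ is regularly varying with index $\chi$,

$$\frac{\log|L_n-gn|}{\log n}\to\chi,\qquad\frac{\log\Delta_n}{\log n}\to\xi\qquad\text{in probability}.$$

For $d=2$, $2<\alpha<7/2$ and $\overline F(x)\sim x^{-\alpha}$, the two scales are $n^{3/(2\alpha-1)}$ and $n^{(\alpha+1)/(2\alpha-1)}$, with no logarithmic corrections.

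REMARK 4.2. The variables $(L_n-gn)/b_n$ are tight as $n\to\infty$. By (4.2) and (3.3), each of their limit laws is atomless and has upper tail asymptotic to $c_*y^{-\beta}$. In particular, no limit is Gaussian or Tracy–Widom.

Two lemmas precede the proof. The first shows that the bound on $g-g_u$ in (2.2) is sharp.

LEMMA 4.1. *For all large levels $u$, $g-g_u\ge cu/t(u)$.*

PROOF. Let $U$ be the level with $b_T\le U<2b_T$. For fixed large $y$ and all large $T$, (3.3) and (2.3) give

$$\mathrm P(L_T>gT+2yb_T)\ge cy^{-\beta},\qquad\mathrm P(L^U_T>gT+yb_T)\le Ce^{-y/2}.$$

Fix $y$ so large that the first bound is at least twice the second. Since $L_T\ge L^U_T$, we conclude that $m(T)-m_u(T)\ge cb_T$ for all large $T$ and all levels $u\le b_T$.

Take $T=kt(u)$ with $k\ge2$ fixed, so that $b_T\sim k^\chi u$ as $u\to\infty$. By (2.2), for large $u$,

$$(g-g_u)T\ge m(T)-m_u(T)-h_u(T)\ge u\big(ck^\chi-C\sqrt{1+k}\big).$$

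Because $\chi>1/2$, the last bracket is positive when $k$ is large enough. □

For $\eta\in(0,1)$ let $w=w(n,\eta)$ be the level with $b_n/\eta\le w<2b_n/\eta$, and put

$$B_{n,\eta}=\{\eta b_n<M_n\le w,\ L_n\ge gn-w\}.$$

LEMMA 4.2. $\displaystyle\lim_{\eta\downarrow0}\limsup_{n\to\infty}\mathrm P(B_{n,\eta}^c)=0.$

PROOF. Apply (2.3) at the level in $[b_n,2b_n)$. Since truncation decreases the passage time,

$$\mathrm P(L_n<gn-s)\le Ce^{-s/(2b_n)},\qquad s>0. \tag{4.3}$$

This disposes of the condition on $L_n$.

Suppose that $L_n\ge gn-w$ and $M_n\in(U/2,U]$ for a level $U>w$. Then $p=\mathbf p_n$ satisfies $L^U(0,p)+L^U(p,n\mathbf 1)\ge gn-2U$. By (2.3), Markov's inequality and (3.4), every level $U\ge b_n$ satisfies

$$\int_{(0,n)^d}\mathrm P\big(L^U(0,p)+L^U(p,n\mathbf 1)\ge gn-2U\big)\,dp\le CV_n(U). \tag{4.4}$$

The Mecke formula and (3.5) therefore give

$$\mathrm P(M_n>w,\ L_n\ge gn-w)\le C\sum_{U>w}\overline F(U/2)V_n(U)\le C\sum_{U>w}\frac{b_n}U\le C\eta .$$

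It remains to consider the event $M_n\le\eta b_n$. Let $u$ be the level in $[\eta b_n,2\eta b_n)$. On this event $L_n=L^u_n$. For large $n$, the ratio $n/t(u)$ lies between $c\eta^{-\theta}$ and $C\eta^{-\theta}$. Lemma 4.1 and (2.2) then give

$$s:=(g-g_u)n\ge c\eta^{1-\theta}b_n,\qquad\operatorname{var}(L^u_n)\le Cb_n^2.$$

Since $\mathrm EL^u_n\le g_un$, (4.3) and Chebyshev's inequality yield

$$\mathrm P(M_n\le\eta b_n)\le\mathrm P(L_n<gn-s/2)+\mathrm P(L^u_n\ge g_un+s/2)\le Ce^{-c\eta^{1-\theta}}+C\eta^{2\theta-2}.$$

The right-hand side vanishes as $\eta\downarrow0$, because $\theta>1$. □

PROOF OF THEOREM 4.1. Lemma 4.2 gives (4.1) for $M_n/b_n$. For the other statements it suffices, by the same lemma, to work on $B_{n,\eta}$ with $\eta$ fixed. On this event $L_n=L_n^w$. By (2.3),

$$\mathrm P(|L_n-gn|>b_n/\delta,\ B_{n,\eta})\le Ce^{-\eta/(2\delta)},$$

which is the upper bound for $|L_n-gn|$.

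We turn to (4.2), which also contains the lower bound for $|L_n-gn|$. On $B_{n,\eta}\cap\{|L_n-a|\le\delta b_n\}$, there is a point $(p,x)$ of $\Pi$ in the cube with $x\in(\eta b_n,w]$ such that $\Sigma_p=L^w(0,p)+L^w(p,n\mathbf 1)$ satisfies

$$\Sigma_p\ge gn-2w,\qquad|x+\Sigma_p-a|\le\delta b_n .$$

The variable $\Sigma_p$ does not involve the point $(p,x)$. We use the Mecke formula, integrate over $x$ first, and then apply (4.4). The probability of the event is thus at most

$$CV_n(w)\sup_{\eta b_n\le s\le w}F([s,s+2\delta b_n]).$$

By (1.1) and the uniform convergence theorem, the upper limit of this expression is at most $C_\eta\delta$. This proves (4.2).

Next, on $B_{n,\eta}\cap\{\Delta_n\le\delta\sqrt{nb_n}\}$ there is a weight above $\eta b_n$ in the cylinder $\{0<\tau(p)<n,\ |p^\perp|\le\delta\sqrt{nb_n}\}$. The mean number of such weights is

$$Cn\big(\delta\sqrt{nb_n}\big)^{d-1}\,\overline F(\eta b_n)\to C\delta^{d-1}\eta^{-\alpha}.$$

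This gives the lower bound for $\Delta_n$.

For the upper bound, note that on $B_{n,\eta}$ every location $p$ on the geodesic has $\Sigma_p\ge gn-2w$. Hence

$$L^w(0,p)\ge g\tau(p)-w\qquad\text{or}\qquad L^w(p,n\mathbf 1)\ge g(n-\tau(p))-w. \tag{4.5}$$

The reflection $p\mapsto n\mathbf 1-p$ interchanges the two alternatives, so we treat only the first.

Take $n$ so large that $w\le n/4$. Tile $\{\tau=0\}$ by translates $H_z$ of a cube of diameter $\sqrt{nw}$, indexed by their centers $z$. Let $\mathcal A_z$ be the event that some point of $\Pi$ has a location $p\in(0,n)^d$ with $p^\perp\in H_z$ and $L^w(0,p)\ge g\tau(p)-w$. On $\mathcal A_z$, let $p^*$ be the location of this kind with the smallest value of $\tau$. Then $\tau(p^*)$ is a stopping time for the filtration generated by the points in the half-spaces $\{\tau\le s\}$.

Put $q=2n\mathbf 1+z$. We have $q>p^*$ and, by (1.4), $\kappa(q-p^*)\le Cw$. By the strong Markov property of $\Pi$ and (2.3), given the points up to time $\tau(p^*)$, the event

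$$L^w(p^*,q)\ge g(2n-\tau(p^*))-Cw$$

has probability at least $1/2$ if $C$ is large. Using (2.3) once more, we obtain

$$\mathrm P(\mathcal A_z)\le2\,\mathrm P\big(L^w(0,q)\ge2gn-Cw\big)\le Ce^{-g\kappa(q)/w}\le Ce^{-c|z|^2/(nw)}.$$

Sum over the cubes that meet $\{|p^\perp|>y\sqrt{nw}\}$, and account for both alternatives in (4.5). The result is

$$\mathrm P\big(\Delta_n>y\sqrt{nw},\ B_{n,\eta}\big)\le Ce^{-cy^2},\qquad y\ge2.$$

Since $w<2b_n/\eta$, the upper bound for $\Delta_n$ follows. □
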